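\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\rd}{\,\mathrm{d}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\def\bx{{\bf x}}
\def\by{{\bf y}}
\def\bz{{\bf z}}
\def\be{{\bf e}}
\def\bv{{\bf v}}
\def\R{\mathbb{R}}
\def\cB{\mathcal{B}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cQ{\mathcal{Q}}
\def\Wr{W_{\textnormal{rep}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Fractal Minimizers of Anisotropic Interaction Energies]{Loss of Dimension and Fractal Global Minimizers for Anisotropic Attractive-Repulsive Interaction Energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider interaction energies with anisotropic Riesz repulsion of order $s$ and quadratic attraction, in the non-convex regime where the Fourier transform of the repulsion changes sign. In every dimension $d$, we prove that each local minimizer is concentrated on a set of Hausdorff dimension strictly less than $d$. We then show that the dimension need not be an integer. For an explicit Coulomb kernel in $\R^3$, with a smooth anisotropy of cubic symmetry, every global minimizer has dimension strictly between $1$ and $2$. Whenever $s\ge1$ and $d-3<s<d-1$, there is an open set of anisotropies for which the dimension of every minimizer lies in an arbitrarily short interval $(s,t]$. In $\R^3$, minimizers with no rectifiable part occur for all $0<s<2$, which is the whole range where convexity can fail. In the plane, strong anisotropy bounds the dimension by $1+o(1)$, and every non-convex Riesz kernel has a minimizer on a segment for a suitable quadratic attraction.
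\end{abstract}

\maketitle

\section{Introduction}

The subject of this work is the functional
\begin{equation}\label{E}
E[\rho]=\frac12\int_{\R^d}\int_{\R^d}W(\bx-\by)\rd\rho(\by)\rd\rho(\bx),\qquad W=\Wr+V,
\end{equation}
on probability measures in $\R^d$, $d\ge2$. The attraction $V$ is a positive definite quadratic form, the model case being $V(\bx)=|\bx|^2$. The repulsion is the \emph{anisotropic} Riesz kernel
\begin{equation}\label{W}
\Wr(\bx)=|\bx|^{-s}\Omega(\bar\bx),\qquad \bar\bx=\bx/|\bx|,\qquad 0<s<d,
\end{equation}
with $\Wr(0)=+\infty$. The value $s=0$ stands for $\Wr(\bx)=-\ln|\bx|+\Omega(\bar\bx)$, and is included only where indicated. The standing assumption on the angle function is
\begin{equation*}
\text{{\bf (H)}: $\Omega\in C^\infty(S^{d-1})$ is even and strictly positive.}
\end{equation*}
A \emph{local minimizer} is a compactly supported probability measure of finite energy which minimizes $E$ in a neighborhood of itself for the Wasserstein distance $d_\infty$. Global minimizers exist and have compact support, see \cite{CCP} and \cite[Appendix B]{CS2}. Thus everything we prove for local minimizers applies to them.

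Away from the origin, the Fourier transform of $\Wr$ has the form $|\xi|^{s-d}\tilde\Omega(\bar\xi)$ with $\tilde\Omega$ smooth. If $\tilde\Omega\ge0$, the energy is strictly convex along linear interpolations with fixed center of mass. This property is called \emph{linear interpolation convexity} (LIC), and we say that $W$ is \emph{non-LIC} if $\tilde\Omega$ takes a negative value.

Much is known in the LIC case. Mora, Rondi and Scardia \cite{MRS} showed that the planar energy of positive edge dislocations is minimized by a vertical wall, and the ellipses which connect this wall to the circle law were found in \cite{CMMRSV}. Carrillo and Shu \cite{CS2} proved that every planar LIC potential has its minimizer on an ellipse, possibly degenerate. Ellipsoids were obtained in three dimensions in \cite{CS3,MMRSV}, and for $\tilde\Omega>0$ and $s\in[d-3,d)\cap(0,5]$ in \cite{FMMRSV}. For Coulomb kernels with $\tilde\Omega>0$ and a general confinement, the minimizer has an $L^2$ density \cite{BX}. We refer to \cite{Mo} for a survey.

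The passage to the non-LIC regime is usually studied through the family
\begin{equation}\label{Walpha}
W_\alpha(\bx)=|\bx|^{-s}\big(1+\alpha\omega(\bar\bx)\big)+V(\bx),\qquad\alpha\ge0,
\end{equation}
with energy $E_\alpha$, under the assumption
\begin{equation*}
\text{{\bf (h)}: $\omega\in C^\infty(S^{d-1})$ is even and not identically zero, and $\min\omega=0$.}
\end{equation*}
The main results of \cite{CS2,CS3} beyond convexity are of two kinds:
\begin{itemize}
\item If $\omega$ vanishes non-degenerately on a single line or plane of dimension greater than $s$, then for large $\alpha$ the minimizer lies in that subspace. This is proved by comparison with an LIC potential.
\item For a general non-LIC potential, the superlevel sets of a local minimizer have empty interior, and certain flat pieces are excluded.
\end{itemize}
The second statement leaves open whether minimizers can have a density. Both papers express the expectation that they are lower dimensional, and \cite{CS3} raises the possibility that they are fractal.

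The question of fractal minimizers is older than these papers. Balagu\'e, Carrillo, Laurent and Raoul \cite{BCLR} bounded the dimension of local minimizers from below for kernels which are superharmonic near the origin, and reported that their simulations never produced a non-integer dimension. For mildly repulsive kernels the support is finite \cite{CFP}. Carrillo and Shu \cite{CS1} built non-homogeneous potentials whose local minimizers have neither isolated points nor superlevel sets with interior, properties which do not force a non-integer dimension. As far as we know, the global minimizers of an attractive-repulsive interaction energy on $\R^d$ have not previously been shown to have non-integer dimension for any kernel.

We prove that the loss of dimension always takes place, and that fractal minimizers do occur. The dimension of a measure is described by the two numbers
\begin{equation}\label{dim}
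\dim_*\rho=\inf\{\dim_HA:\rho(A)>0\},\qquad \dim^*\rho=\inf\{\dim_HA:\rho(\R^d\setminus A)=0\},
\end{equation}
where $A$ ranges over Borel sets. We say that $\rho$ has \emph{no rectifiable part} if it is singular with respect to $\cH^k|_M$ for every $k\in\{0,\dots,d\}$ and every $k$-dimensional $C^1$ submanifold $M$. This is automatic if $[\dim_*\rho,\dim^*\rho]$ contains no integer. The following statements hold for every $V$ and every local minimizer $\rho$:
\begin{itemize}
\item For every non-LIC potential, in any dimension,
\[
s+\gamma\le\dim_*\rho\le\dim^*\rho\le d-\delta,
\]
where $\gamma,\delta>0$ depend only on $\Wr$ (Theorems \ref{thm_lower} and \ref{thm_drop}). The upper bound also holds for $s=0$.
\item Let $d=3$, and let $g$ be a smooth nondecreasing function on $[0,1]$ which vanishes exactly on $[0,\frac{16}{25}]$. For the Coulomb potential
\begin{equation}\label{Coulomb}
W_\alpha(\bx)=\frac1{|\bx|}\Big(1+\alpha\sum_{i=1}^3g\Big(\frac{x_i^2}{|\bx|^2}\Big)\Big)+V(\bx)
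\end{equation}
with $\alpha$ large, we have $1<\dim_*\rho\le\dim^*\rho<2$. With the same anisotropy and $0<s<1$, the minimizers have no rectifiable part (Theorem \ref{thm_cubic}).
\item If $s\ge1$, $d-3<s<d-1$ and $t>s$, then $s<\dim_*\rho\le\dim^*\rho\le t$ for all $\Omega$ in a nonempty open set, which contains polynomials (Theorem \ref{thm_sharp}). This range includes the Coulomb exponent $s=d-2$ for every $d\ge3$.
\end{itemize}
Notice that no hierarchy of scales is built into \eqref{Coulomb}. The fractal structure is produced by the minimization.

The last two items rest on a geometric bound, proved in Section \ref{sec_large}. As $\alpha\to\infty$, the dimension of minimizers cannot exceed the largest dimension of a set whose chords all point into $Z=\{\omega=0\}$, provided that this number is greater than $s$ (Theorem \ref{thm_large}). To prove it, we gather the mass of a small cube into a much smaller copy of such a set, placed at random. The copy has almost no self-energy, and on average it generates almost the same potential as the mass it replaces. The error is controlled by an $L^1$ estimate for the potential near the support, which needs no ellipticity (Proposition \ref{prop_L1}). For \eqref{Coulomb}, the set $Z$ is too small to contain the directions of a plane, but large enough to contain those of a Cantor set of dimension greater than one.

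In $\R^3$ we thus obtain, for every $0<s<2$, a kernel whose minimizers have no rectifiable part for any $V$. This range is optimal: for $2\le s<3$ one always has $\tilde\Omega>0$, and the minimizer has a density \cite{CS3,FMMRSV}. In Section \ref{sec_plane} we show that no such Riesz kernel exists in the plane.

Let us also say what is not proved. Our upper bounds concern the dimension of the measure, and its closed support could be larger. We do not compute the dimension exactly, and for $d=3$, $0<s<1$ we do not exclude the value $1$. Whether a planar minimizer can be fractal for some particular $V$ remains open. Notation and standard facts on dimension are collected in Appendix \ref{app}.

\section{Local minimizers and a lower bound for the dimension}\label{sec_EL}

We write
\[
\langle\mu,\nu\rangle=\iint\Wr(\bx-\by)\rd\mu(\bx)\rd\nu(\by).
\]
This is finite for compactly supported nonnegative measures of finite energy, by the Cauchy--Schwarz inequality for Riesz and logarithmic kernels \cite{La}. Given a local minimizer $\rho$, we set $K=\supp\rho$ and fix $r_0>0$ such that $E[\rho]\le E[\rho']$ whenever $d_\infty(\rho,\rho')\le2r_0$. A ball $\cB(\bx;r_0)$ with $\bx\in K$ is called \emph{admissible}. No rearrangement of the mass inside such a ball lowers the energy. This gives the following form of the usual Euler--Lagrange conditions, cf.\ \cite{BCLR}.

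\begin{lemma}\label{lem_EL}
Let $0\le s<d$, let $\rho$ be a local minimizer, and let $\cB$ be an admissible ball. Put
\begin{equation}\label{u}
u=W*\rho-\frac1{\rho(\cB)}\int_{\cB}W*\rho\rd\rho .
\end{equation}
Then
\begin{equation}\label{EL}
u\ge0\ \text{ Lebesgue-a.e.\ in }\cB,\qquad u=0\ \ \rho\text{-a.e.\ in }\cB,\qquad u\le0\ \text{ on }K\cap\cB .
\end{equation}
If $0\le\nu\le\rho|_{\cB}$, and $\nu'\ge0$ is a measure on $\cB$ with finite energy and the same mass as $\nu$, then
\begin{equation}\label{EL2}
2\int u\rd\nu'+\langle\nu'-\nu,\nu'-\nu\rangle\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\sigma$ be a probability measure of finite energy on $\cB$. Differentiating the energy of $\rho+a(\sigma-\rho|_\cB/\rho(\cB))$ at $a=0^+$ gives $\int u\rd\sigma\ge0$. Taking for $\sigma$ normalized restrictions of Lebesgue measure and of $\rho$, we get $u\ge0$ almost everywhere in $\cB$ for both measures. Since $\int_\cB u\rd\rho=0$, the second assertion in \eqref{EL} follows. By lower semicontinuity, $\{u>0\}\cap\cB$ is open. Being $\rho$-null, it does not meet $K$.

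The measure $\mu=\nu'-\nu$ has mass zero, so $\iint V(\bx-\by)\rd\mu\rd\mu=-2V(\int\bx\rd\mu)\le0$. Hence
\[
0\le2E[\rho+\mu]-2E[\rho]\le2\int u\rd\mu+\langle\mu,\mu\rangle ,
\]
and $\int u\rd\nu=0$ by \eqref{EL}.
\end{proof}

Finiteness of the energy already gives $\dim_*\rho\ge s$. For integer $s$ we need a strict inequality, and we cannot assume superharmonicity as in \cite{BCLR}. We use the hole-filling idea of Widman \cite{Wi} instead. With $\Lambda=\max_{|\bz|=1}V(\bz)$, define
\[
J_\bx(r)=\int_{\cB(\bx;r)}\frac{\rd\rho(\by)}{|\bx-\by|^{s}},\qquad
P_\bx(r)=\Lambda r^2+\int\frac{r^2\rd\rho(\by)}{(r+|\bx-\by|)^{s+2}} .
\]

\begin{theorem}\label{thm_lower}
Let $0<s<d$ and let $\Omega$ satisfy {\bf (H)}. There are $\gamma,C>0$, depending only on $\Wr$, such that every local minimizer satisfies
\begin{equation}\label{decay}
J_\bx(\lambda r)\le C\lambda^\gamma P_\bx(r),\qquad \bx\in K,\quad 0<r\le r_0,\quad0<\lambda\le1 .
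\end{equation}
In particular, $\dim_*\rho\ge s+\gamma$.
\end{theorem}

\begin{proof}
Fix $\bx\in K$ and drop it from the notation. Let $\phi_r$ be the uniform probability density on $\cB(0;r)$. By \eqref{EL}, $(W*\rho)(\bx)\le(W*\phi_r*\rho)(\bx)<\infty$. We have $V*\phi_r-V\le\Lambda r^2$ and
\[
(\Wr-\Wr*\phi_r)(\bz)\ge c|\bz|^{-s}\chi_{\{|\bz|<r\}}-\frac{Cr^2}{(r+|\bz|)^{s+2}} .
\]
Indeed, for $|\bz|<2r$ this follows from $\Wr*\phi_r\le Cr^{-s}$, and for $|\bz|\ge2r$ from a second order Taylor expansion. Therefore $J(r)\le CP(r)$.

Now consider
\[
\Phi(r)=\int_0^rP(a)\frac{\rd a}a=\frac{\Lambda r^2}2+\int\Big(\int_0^r\frac{a\rd a}{(a+|\bx-\by|)^{s+2}}\Big)\rd\rho(\by).
\]
The inner integral is comparable to $|\bx-\by|^{-s}$ if $|\bx-\by|<r$, and is at most $r^2|\bx-\by|^{-s-2}$ otherwise. Hence
\[
cJ(r)\le\Phi(r)\le C\big(J(r)+P(r)\big)\le\gamma^{-1}P(r)=\gamma^{-1}r\Phi'(r)
\]
for some $\gamma>0$. So $r^{-\gamma}\Phi(r)$ is nondecreasing on $(0,r_0]$, which gives \eqref{decay}. Finally, $\rho(\cB(\bx;r))\le r^sJ_\bx(r)\le C_\rho r^{s+\gamma}$ for $\bx\in K$ and $r\le r_0$, and (A2) applies.
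\end{proof}

\section{Minimizers of non-LIC potentials}\label{sec_drop}

\begin{theorem}\label{thm_drop}
Let $0\le s<d$, let $\Omega$ satisfy {\bf (H)}, and suppose that $\tilde\Omega$ takes a negative value. There is $\delta>0$, depending only on $\Wr$, such that $\dim^*\rho\le d-\delta$ for every local minimizer $\rho$.
\end{theorem}

\begin{remark}
Combined with \cite[Theorem 3.1]{CS2}, this gives a dichotomy for $d=2$ and $0<s<1$. A global minimizer is either one of the explicit densities on an ellipse, or purely singular.
\end{remark}

The proof uses that $\Wr$ is conditionally positive definite on small pieces of a minimizer. The same principle underlies the results on empty interior in \cite{BGMPV,CS1}. We combine it with a magnification lemma in the spirit of Furstenberg \cite{Fu}, arranged so that the energy of the magnified measures stays bounded. Here $\nu^Q$ is the normalized restriction of $\nu$ to a dyadic cube $Q$, rescaled to the unit cube.

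\begin{lemma}\label{lem_blow}
Let $0<t<m$ and $0<\delta_k\to0$. Let $\nu_k$ be nonzero finite measures on $\R^m$ with $\nu_k(Q)\le C_k2^{-n(m-\delta_k)}$ for all $n\ge0$ and $Q\in\cQ_n$. Then there are dyadic cubes $Q_k$ with $\nu_k(Q_k)>0$ such that $\nu_k^{Q_k}$ converges weakly to Lebesgue measure on $[0,1]^m$, and $\limsup_kI_t(\nu_k^{Q_k})<\infty$.
\end{lemma}

\begin{proof}
Put $A_n(\nu)=2^{nm}\sum_{Q\in\cQ_n}\nu(Q)^2$. For a probability measure $\mu$ on $[0,1)^m$,
\begin{equation}\label{Aj}
A_j(\mu)-1=2^{jm}\sum_{Q\in\cQ_j,\ Q\subset[0,1)^m}\big(\mu(Q)-2^{-jm}\big)^2,\qquad I_t(\mu)\le C\sum_{j\ge0}2^{-j(m-t)}A_j(\mu).
\end{equation}
Fix $k$ and omit it. Since $A_n(\nu)\le C2^{n\delta}$, the sequence $2^{-2n\delta}A_n(\nu)$ attains its maximum at some $n$. For this $n$, let $p_Q$, $Q\in\cQ_n$, be the probability weights proportional to $\nu(Q)^2$. Then
\[
\sum_Qp_QA_j(\nu^Q)=\frac{A_{n+j}(\nu)}{A_n(\nu)}\le2^{2j\delta},\qquad j\ge0 .
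\]
Hence, with $\kappa=(m-t)/2$, some $Q$ with $p_Q>0$ satisfies
\[
\sum_{j\ge0}2^{-\kappa j}\big(A_j(\nu^Q)-1\big)\le\sum_{j\ge0}2^{-\kappa j}\big(2^{2j\delta}-1\big).
\]
The terms on the left are nonnegative, and the right side tends to $0$ with $\delta$. So $A_j(\nu_k^{Q_k})\to1$ for each $j$, and for large $k$ we have $A_j(\nu_k^{Q_k})\le1+2^{\kappa j}$ for all $j$. Both conclusions follow from \eqref{Aj}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_drop}]
Call a compactly supported measure $\nu\ge0$ of finite energy \emph{stable} if $\langle f\nu,f\nu\rangle\ge0$ for every bounded real Borel function $f$ with $\int f\rd\nu=0$. Stability is preserved by restriction, normalization, translation and dilation. For $s=0$ a dilation adds a constant to the kernel, which has no effect because $f\nu$ has mass zero. The restriction $\nu$ of a local minimizer to an admissible ball is stable, by \eqref{EL} and \eqref{EL2} with $\nu'=(1+f)\nu$ and $|f|\le1$.

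Suppose that there are local minimizers $\rho_k$, possibly for different $V$, with $\dim^*\rho_k>d-1/k$. By (A3), there are a constant $C_k$ and a set $F_k$ of positive $\rho_k$-measure, contained in an admissible ball, such that
\[
\rho_k(Q_n(\bx))\le C_k2^{-n(d-1/k)},\qquad\bx\in F_k,\quad n\ge0 .
\]
Apply Lemma \ref{lem_blow} to $\rho_k|_{F_k}$, with some $t\in(s,d)$. We obtain stable probability measures $\mu_k$ which converge to Lebesgue measure on $[0,1]^d$ and have bounded $t$-energy.

Let $f\in C_c^\infty((0,1)^d)$ be real with $\int f\rd\bx=0$, and test the stability of $\mu_k$ with $f-\int f\rd\mu_k$. Since $|\bz|^t\Wr(\bz)\to0$ as $\bz\to0$, a small neighborhood of the diagonal contributes little, uniformly in $k$. We may therefore pass to the limit and get $\langle f,f\rangle\ge0$.

Choose $\xi_0\in S^{d-1}$ with $\tilde\Omega(\xi_0)<0$ and $0\ne\zeta\in C_c^\infty((0,1)^d)$. Apply the last inequality to the real and imaginary parts of $\Delta(\zeta e^{2\pi iR\xi_0\cdot\bx})$. The distribution $|\xi|^4\widehat{\Wr}$ is homogeneous of degree $s+4-d>-d$, also when $s=0$, so it is a locally integrable function. Thus
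\[
0\le\int|\xi|^{s+4-d}\,\tilde\Omega(\bar\xi)\,|\hat\zeta(\xi-R\xi_0)|^2\rd\xi=R^{s+4-d}\big(\tilde\Omega(\xi_0)\|\zeta\|_{L^2}^2+o(1)\big)
\]
as $R\to\infty$, a contradiction.
\end{proof}

\section{Dimension of minimizers for large $\alpha$}\label{sec_large}

Let $Z\subset S^{d-1}$ be closed and symmetric. A compact set $A\subset\R^d$ is a \emph{$Z$-set} if $(\bx-\by)/|\bx-\by|\in Z$ for all distinct $\bx,\by\in A$. Translates and dilates of $Z$-sets are $Z$-sets. We define
\[
D(Z)=\sup\{\dim_HA:\ A\text{ is a $Z$-set}\}.
\]

\begin{theorem}\label{thm_large}
Let $\omega$ satisfy {\bf (h)}, put $Z=\{\omega=0\}$, and assume
\[
\max\{0,d-3\}<s<D(Z)<t .
\]
There is $\epsilon>0$ with the following property. If $\Omega$ satisfies {\bf (H)} and $\|\Omega-\omega\|_{C^3}<\epsilon$, then $\dim^*\rho\le t$ for every $V$ and every local minimizer $\rho$ of $E$.

In particular, every local minimizer of $E_\alpha$ satisfies $\dim^*\rho\le t$ when $\alpha>1/\epsilon$.
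\end{theorem}

The last sentence follows by dividing $W_\alpha$ by $\alpha$.

\begin{remark}
For $d=2$ we always have $D(Z)=1$, because some segment is a $Z$-set and every $Z$-set lies on a Lipschitz graph. So for $0<s<1$ and any $\omega$ satisfying {\bf (h)}, all local minimizers obey $\dim^*\rho\le1+o(1)$ as $\alpha\to\infty$. This includes the example with two preferred directions in \cite[Section 9.4]{CS2}. The same bound holds for $d=3$ and $0<s<1$ if $Z$ misses a great circle. This covers axisymmetric $\omega$ which vanish only at an intermediate polar angle, a case left open in \cite{CS3}.
\end{remark}

\subsection{Size of the potential near the support}

By \eqref{EL2}, the price of moving mass away from $K$ is measured by $u$. The next estimate says that, at distance $r$ from a typical point $\bx$, this price is at most of order $r^{-s}\rho(\cB(\bx;r))$. We write $N_r(F)$ for the open $r$-neighborhood of $F$.

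\begin{proposition}\label{prop_L1}
Let $\max\{0,d-3\}<s<d$, let $\rho,\cB,u$ be as in Lemma \ref{lem_EL}, and let $F\subset K\cap\cB$ be compact. Then
\begin{equation}\label{L1}
\limsup_{r\to0}\ r^{s-d}\int_{N_r(F)}u\rd\bx\le C_1\rho(F),
\end{equation}
where $C_1$ depends only on $d$, $s$ and an upper bound for $\|\Omega\|_{C^3}$.
\end{proposition}

It is essential that $C_1$ does not depend on $\min\Omega$. The proof compares $u$ with polynomials of degree at most two, for which we use the norm $\|p\|=\int_{\cB(0;1)}|p|$.

\begin{lemma}\label{lem_poly}
There is $C_0=C_0(d)$ such that for every $\lambda\in(0,1)$ some $\theta>0$ has the following property. If $\deg p\le2$, $\|p\|=1$ and $\int_{\cB(0;3)}p_-\le\theta$, then the set $S=\{|\by|\le1:p(\by)\le\theta\}$ satisfies $\int_{N_\lambda(S)}|p|\le C_0\lambda^3$.
\end{lemma}

\begin{proof}
Suppose that $p_n$ and $S_n$ violate the conclusion for $\theta=1/n$. Along a subsequence $p_n\to p$, with $\|p\|=1$ and $p\ge0$ on $\cB(0;3)$. Let $S_\infty=\{|\by|\le1:p(\by)=0\}$. For large $n$ we have $\emptyset\ne S_n\subset N_\lambda(S_\infty)$. Both $p$ and $\nabla p$ vanish on $S_\infty$. As $p\ne0$, its Hessian is nonzero, and so $S_\infty$ lies in a hyperplane. Hence $N_{2\lambda}(S_\infty)$ has volume at most $C\lambda$, and $p\le C\lambda^2$ on it, with $C=C(d)$. It follows that $\limsup_n\int_{N_\lambda(S_n)}|p_n|\le C^2\lambda^3$, a contradiction if $C_0=2C^2$.
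\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_L1}]
Let $r$ be so small that $N_{3r}(F)\subset\cB$, and let $\lambda\in(0,1)$.

{\bf STEP 1}: A local inequality. Put $T(\bx)=\int(1+|\bx-\by|/r)^{-s-3}\rd\rho(\by)$. We claim that for $\bx\in F$,
\begin{equation}\label{local}
\int_{N_{\lambda r}(F\cap\cB(\bx;r))}u\le C_0\lambda^3\int_{\cB(\bx;r)}u+C_\lambda r^{d-s}T(\bx).
\end{equation}
Let $\rho'$ and $F'$ be the images of $\rho$ and $F\cap\cB(\bx;r)$ under $\by\mapsto(\by-\bx)/r$, and write $T=T(\bx)$. The function $U(\by)=r^su(\bx+r\by)$ is the sum of $\Wr*\rho'$ and a quadratic polynomial. Fix a smooth cutoff $0\le\zeta\le1$, supported in $\cB(0;1)$ and equal to $1$ near $0$, and decompose
\[
U=w+p+h,\qquad w=(\zeta\Wr)*\rho'\ge0,
\]
where $p$ is the second order Taylor polynomial of $U-w$ at $0$. The third derivatives of $(1-\zeta)\Wr$ are bounded by $C(1+|\bz|)^{-s-3}$. Therefore
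\[
\int_{\cB(0;3)}w\le CT,\qquad\sup_{\cB(0;3)}|h|\le CT .
\]
By \eqref{EL}, $U\ge0$ a.e.\ in $\cB(0;3)$ and $U\le0$ on $F'$. Consequently
\[
\int_{\cB(0;3)}p_-\le CT,\qquad p\le CT\ \text{ on }F',\qquad\|p\|\le\int_{\cB(0;1)}U+CT .
\]
If $CT\le\theta\|p\|$, then Lemma \ref{lem_poly} applied to $p/\|p\|$ gives $\int_{N_\lambda(F')}|p|\le C_0\lambda^3\|p\|$. Otherwise $\int_{\cB(0;2)}|p|\le C_\lambda T$. In both cases
\[
\int_{N_\lambda(F')}U\le C_0\lambda^3\int_{\cB(0;1)}U+C_\lambda T,
\]
which is \eqref{local}.

{\bf STEP 2}: Summation. Let $\{\bx_i\}$ be a maximal $r$-separated subset of $F$. The balls $\cB(\bx_i;r)$ cover $F$, lie in $N_r(F)$, and have bounded overlap. Since $s+3>d$,
\[
\sum_iT(\bx_i)\le C\,b(r),\qquad b(r):=\int\Big(1+\frac{\dist(\by,F)}r\Big)^{d-s-3}\rd\rho(\by)\le1,
\]
and $b(r)\to\rho(F)$ as $r\to0$. Write $Y(r)=r^{s-d}\int_{N_r(F)}u$. Summing \eqref{local} over the $\bx_i$ gives
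\[
Y(\lambda r)\le C\lambda^{s+3-d}\,Y(r)+C_\lambda b(r).
\]
Fix $\lambda$ with $C\lambda^{s+3-d}\le1/2$. The function $Y$ is bounded on an interval $[\lambda r_1,r_1]$, and hence on $(0,r_1]$ by iteration. Taking the upper limit as $r\to0$ proves \eqref{L1}.
\end{proof}

\subsection{A random competitor}

Let $\sigma$ be a probability measure on $\cB(0;1/2)$ with $I_s(\sigma)<\infty$. Let $\phi$ be the uniform probability density on this ball, and let $\psi=\sigma*\phi$. Thus $\psi$ is a bounded probability density on $\cB(0;1)$. A subscript $\ell$ denotes the image under dilation by $\ell$, so that $\psi_\ell=\ell^{-d}\psi(\cdot/\ell)$.

\begin{lemma}\label{lem_cloud}
Let $0<s<d$ and let $\rho,\cB,u$ be as in Lemma \ref{lem_EL}. If $0\le\nu\le\rho$ has mass $m$ and $N_\ell(\supp\nu)\subset\cB$, then
\begin{equation}\label{cloud}
2\langle\nu*\psi_\ell,\nu\rangle-\langle\nu,\nu\rangle\le m^2\ell^{-s}\langle\sigma,\sigma\rangle+2\int u\,(\nu*\psi_\ell)\rd\bx .
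\end{equation}
\end{lemma}

\begin{proof}
We may assume $m>0$. Let $\bz$ be a random point with law $m^{-1}\nu*\phi_\ell$, and let $\nu'$ be the translate of $m\sigma_\ell$ by $\bz$. Then $\langle\nu',\nu'\rangle=m^2\ell^{-s}\langle\sigma,\sigma\rangle$, and the expectation of $\nu'$ is $\nu*\psi_\ell$. Take the expectation of \eqref{EL2}. Fubini's theorem applies because $u$ and $\Wr$ are bounded below.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_large}]
We may assume $t<d$, and we take $\epsilon\le1$. Fix $q\in(D(Z),t)$. Since $D(Z)>s$, by (A1) we can choose the measure $\sigma$ above to be supported on a $Z$-set. As $\Omega\le\epsilon$ on $Z$,
\begin{equation}\label{sigma}
\langle\sigma,\sigma\rangle\le\epsilon I_s(\sigma).
\end{equation}
Constants $C$ below may depend on $d,s,q,\omega,\sigma$, but not on $\epsilon,\Omega,V$ or $\rho$. A number $\eta>0$, depending only on $d$ and $t-q$, will be fixed in STEP 3.

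{\bf STEP 1}: Measures of dimension $q$ have chords outside $Z$. Let $\cF$ be the weakly compact set of measures $\mu\ge0$ on $[0,1]^d$ with $\mu(\cB(\bx;r))\le6^dr^q$ for all balls. With $\kappa=\min\{1,(q-s)/2\}$, the energy $I_{s+\kappa}$ is bounded on $\cF$. Hence
\[
E_\omega(\mu)=\iint\omega\Big(\frac{\bx-\by}{|\bx-\by|}\Big)\frac{\rd\mu(\bx)\rd\mu(\by)}{|\bx-\by|^s}
\]
is weakly continuous on $\cF$. If $E_\omega(\mu)=0$, then $\supp\mu$ is a $Z$-set, and $\mu=0$ by (A2) because $q>D(Z)$. So there is $c_\eta>0$ such that
\begin{equation}\label{ceta}
\mu\in\cF,\quad E_\omega(\mu)<c_\eta\quad\Longrightarrow\quad\mu(\R^d)\le\eta .
\end{equation}
Treating $|\bz|\le2\lambda$ and $|\bz|>2\lambda$ separately, we see that $|\Wr*\psi_\lambda-\Wr|(\bz)\le C\lambda^\kappa|\bz|^{-s-\kappa}$. Therefore
\begin{equation}\label{smooth}
2\langle\mu*\psi_\lambda,\mu\rangle-\langle\mu,\mu\rangle\ge E_\omega(\mu)-C\epsilon-C\lambda^\kappa,\qquad\mu\in\cF,\quad0<\lambda<1 .
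\end{equation}

{\bf STEP 2}: At each small scale, little mass decays with exponent $q$. After a translation, $\rho$ gives no mass to the boundary of any dyadic cube. Fix a dyadic cube $Q_*$ with $\rho(Q_*)>0$ and diameter less than $r_0$. Its closure lies in an admissible ball, and we let $u$ be the corresponding function \eqref{u}. Define
\[
G_n=\big\{\bx\in Q_*:\ \rho(Q_{n+j}(\bx))\le2^{-jq}\rho(Q_n(\bx))\text{ for all }j\ge0\big\}.
\]
We claim that, if $\epsilon$ is small enough, then
\begin{equation}\label{Gn}
\rho(G_n)\le2\eta\,\rho(Q_*)\qquad\text{for all large }n .
\end{equation}

Put $M=2\cdot3^dC_1/\eta$, where $C_1$ corresponds to the bound $\|\omega\|_{C^3}+1$ in Proposition \ref{prop_L1}. Let $\lambda=2^{-N}$, with $N\ge1$ to be chosen, and set $r=2^{-n}$, $\ell=\lambda r$. Call a cube $Q'\in\cQ_{n+N}$ inside $Q_*$ \emph{bad} if
\[
\int_{N_\ell(K\cap Q')}u>M\ell^{d-s}\rho(Q').
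\]
The sets $N_\ell(K\cap Q')$ overlap at most $3^d$ times. By Proposition \ref{prop_L1} with $F=K\cap\overline{Q_*}$, the bad cubes have total mass at most $\eta\rho(Q_*)$ once $n$ is large.

Take $Q\in\cQ_n$ inside $Q_*$ with $\rho(Q)>0$. Let $\nu$ be the restriction of $\rho$ to the points of $G_n\cap Q$ which lie in no bad cube. Let $\mu$ be the measure $\nu/\rho(Q)$, rescaled from $Q$ to the unit cube. By the definition of $G_n$, each cube of $\cQ_j$ has $\mu$-measure at most $2^{-jq}$, so $\mu\in\cF$. For $\nu$-a.e.\ $\bx$ we have
\[
\int_{\cB(\bx;\ell)}u\le M\ell^{d-s}\rho(Q_{n+N}(\bx))\le M\ell^{d-s}\lambda^q\rho(Q).
\]
Since $\psi$ is bounded and $u\ge0$ a.e., it follows that
\[
\int u\,(\nu*\psi_\ell)\rd\bx\le CM\lambda^{q-s}r^{-s}\rho(Q)^2 .
\]
For large $n$, Lemma \ref{lem_cloud} applies to $\nu$. Divide \eqref{cloud} by $r^{-s}\rho(Q)^2$, and use \eqref{sigma} and \eqref{smooth}. The result is
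\[
E_\omega(\mu)\le C\big(\lambda^\kappa+M\lambda^{q-s}+\epsilon\lambda^{-s}\big).
\]
We choose first $N$ and then $\epsilon$ so that the right side is less than $c_\eta$. These choices do not depend on $\Omega$, $V$, $\rho$ or $Q_*$. By \eqref{ceta}, $\nu$ has mass at most $\eta\rho(Q)$. Summing over $Q$ and adding the bad cubes proves \eqref{Gn}.

{\bf STEP 3}: Counting scales. We use a variant of the lemma of Pliss \cite{Pl}, close to the local entropy averages of \cite{HS}. For $\rho$-a.e.\ $\bx\in Q_*$, the quantities
\[
f_n(\bx)=-\log_2\rho(Q_n(\bx))-nq,\qquad X_n(\bx)=\log_2\frac{\rho(Q_n(\bx))}{\rho(Q_{n+1}(\bx))}\ge0
\]
are finite. Let $n_0$ be the generation of $Q_*$. Each cube has $2^d$ children, and $a(\log_2a)^2$ is bounded on $(0,1]$. Hence $\int_{Q_*}X_n^2\rd\rho\le C_d\,\rho(Q_*)$ for $n\ge n_0$.

Let $A$ be the set where $\liminf_n\big(-n^{-1}\log_2\rho(Q_n(\bx))\big)>t$. On $A\cap Q_*$, the numbers $m_n=\min_{k\ge n}f_k$ are finite and nondecreasing, and $\liminf_nm_n/n\ge t-q$. If $m_{n+1}(\bx)>m_n(\bx)$, then $m_n(\bx)=f_n(\bx)$. This means that $\bx\in G_n$, and moreover $m_{n+1}-m_n\le f_{n+1}-f_n\le X_n$ at $\bx$. Thus
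\[
\liminf_{n\to\infty}\frac1n\sum_{k=n_0}^nX_k\chi_{G_k}\ge t-q\qquad\rho\text{-a.e.\ on }A\cap Q_* .
\]
Fatou's lemma, the Cauchy--Schwarz inequality and \eqref{Gn} now give
\[
(t-q)\,\rho(A\cap Q_*)\le(2C_d\eta)^{1/2}\rho(Q_*).
\]
With $\eta=(t-q)^2/(8C_d)$, we get $\rho(A\cap Q_*)\le\frac12\rho(Q_*)$ for all sufficiently small dyadic cubes. By the martingale convergence theorem, $\rho(A)=0$. Then (A3) gives $\dim^*\rho\le t$.
\end{proof}

\section{Fractal minimizers: an example with cubic symmetry}\label{sec_cubic}

Let $g$ be a smooth nondecreasing function on $[0,1]$ which vanishes exactly on $[0,\frac{16}{25}]$. On $S^2$ we consider
\begin{equation}\label{cubic}
\omega(\bar\bx)=\sum_{i=1}^3g(\bar x_i^2),\qquad Z_c=\{\omega=0\}=\Big\{\bar\bx\in S^2:\max_i|\bar x_i|\le\frac45\Big\}.
\end{equation}

\begin{theorem}\label{thm_cubic}
Let $d=3$ and let $\omega$ be given by \eqref{cubic}. There is $s_*\in(1,2)$ such that the following holds for every $0<s<s_*$ and all sufficiently large $\alpha$. For every $V$, every local minimizer $\rho$ of $E_\alpha$ has no rectifiable part and satisfies
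\[
s<\dim_*\rho\le\dim^*\rho<2 .
\]
In particular, in the Coulomb case $s=1$, every global minimizer has dimension strictly between $1$ and $2$.
\end{theorem}

We will take $s_*=D(Z_c)$. The proof requires two bounds on this number and, for $s<1$, an argument which excludes curves.

\subsection{Sets with prescribed chord directions}

The first lemma is stated in any dimension for later use. Related results on direction sets can be found in \cite{IMS}.

\begin{lemma}\label{lem_upper}
Let $d\ge3$, and let $Z\subset S^{d-1}$ be closed and symmetric. If $Z$ does not contain the unit sphere of any hyperplane, then $D(Z)<d-1$.
\end{lemma}

\begin{proof}
After a rotation, $Z$ misses a neighborhood of the last coordinate direction. So there is $L$ such that every $Z$-set is the graph of an $L$-Lipschitz function over a compact subset of $\R^{d-1}$. Suppose $D(Z)\ge d-1$. Then there are $Z$-sets whose bases $F_k$ have dimension tending to $d-1$. Apply Lemma \ref{lem_blow} to measures on $F_k$ given by (A1). After translating and dilating the $Z$-sets, we may assume that every point of $[0,1]^{d-1}$ is a limit of points of $F_k$.

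Extend the functions to $L$-Lipschitz functions on $\R^{d-1}$, and subtract their values at the origin. A subsequence converges uniformly on $[0,1]^{d-1}$. Since $Z$ is closed, the graph of the limit over this cube is a $Z$-set. At an interior point of differentiability, every unit tangent vector is a limit of chord directions. Hence $Z$ contains the unit sphere of the tangent hyperplane, a contradiction.
\end{proof}

For $\be=(e_1,e_2,e_3)\in S^2$, let $i(\be)$ be an index for which $|e_i|$ is largest. Let $\bv(\be)$ be a unit vector orthogonal to $\be$ whose $i(\be)$-th coordinate is zero. Notice that $|e_j|\le1/\sqrt2$ for $j\ne i(\be)$. Tilting $\be$ toward either of $\pm\bv(\be)$ moves it away from the nearest coordinate axis. This allows us to corrugate a segment indefinitely without leaving $Z_c$.

\begin{lemma}\label{lem_snow}
We have $1<D(Z_c)<2$.
\end{lemma}

\begin{proof}
Every unit vector ${\bf n}$ has a coordinate with $n_i^2\le1/3$. The maximum of $\bar x_i^2$ on the great circle orthogonal to ${\bf n}$ is $1-n_i^2\ge2/3>16/25$. So $Z_c$ contains no great circle, and Lemma \ref{lem_upper} gives the upper bound.

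For the lower bound, put $Z'=\{\be\in S^2:\max_i|e_i|\le3/4\}$ and $\beta=1/25$. Since $1/\sqrt2+\beta<3/4$,
\begin{equation}\label{inv}
\be\in Z',\quad|a|\le\beta\quad\Longrightarrow\quad\frac{\be+a\bv(\be)}{\sqrt{1+a^2}}\in Z' .
\end{equation}
Let $M$ be a large integer and $\theta=(1+\beta^2)^{1/4}/(2M)$. Given a segment $I=[\bx,\bx+L\be]$ with $\be\in Z'$, consider the zigzag
\[
\bx+a\be+\beta\dist\Big(a,\frac LM\mathbb Z\Big)\bv(\be),\qquad0\le a\le L .
\]
Shrink each of its $2M$ edges about its midpoint by the factor $(1+\beta^2)^{-1/4}$, and call the resulting segments the children of $I$. They have length $\theta L$ and lie within distance $\theta L$ of $I$. Distinct children are at distance at least $c\theta L$, with $c>0$ independent of $M$. By \eqref{inv}, every chord of the zigzag has its direction in $Z'$. In particular the construction can be iterated, and all descendants of $I$ lie within distance $2\theta L$ of $I$.

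Start from a unit segment with direction in $Z'$. Every infinite line of descent converges to a point, and these points form a compact set $A$. Consider two lines of descent whose last common segment has length $L$. Their limits $\bx,\by$ lie within $2\theta^2L$ of two distinct children. Hence
\[
|\bx-\by-\bz|\le4\theta^2L\qquad\text{for some $\bz$ with $|\bz|\ge c\theta L$ and $\bar\bz\in Z'$.}
\]
Fix $M$ so that $8\theta/c\le1/20$. Then $|\bx-\by|\ge c\theta L/2$, and the direction of $\bx-\by$ is within $1/20$ of $Z'$. Thus $A$ is a $Z_c$-set.

Give equal mass to all segments of a generation. This defines a probability measure on $A$ for which sets of diameter less than $c\theta^j/2$ have mass at most $(2M)^{-j}$. By (A2), $\dim_HA\ge\ln(2M)/\ln(1/\theta)>1$.
\end{proof}

\subsection{Instability of curves}

In \cite[Theorem 5.5]{CS2}, a transversal oscillation is used to destabilize the explicit vertical wall. The next proposition extends this idea to the part of an arbitrary local minimizer which lies on a curve.

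\begin{proposition}\label{prop_curve}
Let $0<s<1$, let $\Omega$ satisfy {\bf (H)}, and let $\rho$ be a local minimizer. Let $\Gamma\subset\R^d$ be a compact embedded $C^1$ arc, and let $f\,\cH^1|_\Gamma$ be the absolutely continuous part of $\rho$ with respect to $\cH^1|_\Gamma$. At $\cH^1$-a.e.\ point of $\Gamma$ where $f>0$, the unit tangent $\be$ satisfies $\nabla^2\Wr(\be)\ge0$.
\end{proposition}

\begin{proof}
By the differentiation theorem for measures, almost every such point has the following properties once it is moved to the origin. The measures $\rho_r(A)=\rho(rA)/r$ converge vaguely to $f(0)\cH^1|_{\R\be}$ as $r\to0$, and $\rho(\cB(0;R))\le CR$ for all $R>0$.

Suppose that $\partial_\bv^2\Wr(\be)<0$ for a unit vector $\bv$. Choose $\beta\in(0,1/2)$ such that
\begin{equation}\label{conc}
\Wr(\be+a\bv)+\Wr(\be-a\bv)<2\Wr(\be),\qquad0<|a|\le\beta .
\end{equation}
Take $h\in C_c^\infty(\cB(0;1))$ with $h(0)\ne0$ and $|\nabla h|\le\beta$. For small $r$, compare $\rho$ with its two images under $\bx\mapsto\bx\pm rh(\bx/r)\bv$, and add the two inequalities. The attraction contributes $O(r^2\rho(\cB(0;r)))=O(r^3)$. After division by $r^{2-s}$ we get
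\begin{equation}\label{kineq}
\iint k\rd\rho_r\rd\rho_r\ge-Cr^{1+s},\qquad k(\bx,\by)=\sum_\pm\Big(\Wr\big(\bx-\by\pm(h(\bx)-h(\by))\bv\big)-\Wr(\bx-\by)\Big).
\end{equation}

The kernel $k$ is continuous off the diagonal, and vanishes unless $\bx$ or $\by$ lies in $\cB(0;1)$. It satisfies $|k|\le C\min\{|\bx-\by|^{-s},|\bx-\by|^{-s-2}\}$. By the growth bound on $\rho$, the region $|\bx-\by|>R\ge1$ contributes $O(R^{-1-s})$ to the integral. The same growth bound gives $P_\bx(r)\le Cr^{1-s}$ for $\bx\in K\cap\cB(0;r)$. So by \eqref{decay}, the region $|\bx-\by|<\lambda$ contributes $O(\lambda^\gamma)$. Both estimates are uniform in $r$, and we may pass to the limit in \eqref{kineq}:
\[
\int_\R\int_\R k(a\be,b\be)\rd a\rd b\ge0 .
\]
However, $\Wr$ is even and homogeneous, and $|h(a\be)-h(b\be)|\le\beta|a-b|$. By \eqref{conc}, the integrand is nonpositive, and it is negative wherever $h(a\be)\ne h(b\be)$. This is a contradiction.
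\end{proof}

\begin{remark}
For $d=2$ and $\omega=\cos^4\theta$, we have $\partial_{x_1}^2\Wr(0,1)=-s$ for every $\alpha$. Hence no local minimizer has a part with a density on a vertical segment. This possibility was left open for large $\alpha$ in \cite[Section 9.2]{CS2}.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm_cubic}]
Put $s_*=D(Z_c)$, which lies in $(1,2)$ by Lemma \ref{lem_snow}. The bounds on the dimension follow from Theorem \ref{thm_lower} and from Theorem \ref{thm_large} with $t\in(s_*,2)$. They exclude rectifiable parts of dimension $0$, $2$ and $3$, and also of dimension $1$ if $s\ge1$.

Let $s<1$, $\be\in S^2$ and $i=i(\be)$. Near $\be$, only the $i$-th term of \eqref{cubic} can be nonzero. With $\bv=\bv(\be)$ and $a$ small,
\[
\Wr(\be+a\bv)=(1+a^2)^{-s/2}\Big(1+\alpha g\Big(\frac{e_i^2}{1+a^2}\Big)\Big)\le(1+a^2)^{-s/2}\,\Wr(\be).
\]
So $\partial^2_\bv\Wr(\be)<0$ for every $\be$, and Proposition \ref{prop_curve} excludes a rectifiable part of dimension $1$.
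\end{proof}

\section{Minimizers of dimension close to $s$}\label{sec_sharp}

We now treat more singular kernels and higher dimensions. The result also shows that the gain $\gamma$ in Theorem \ref{thm_lower} cannot be made independent of $\Omega$.

\begin{theorem}\label{thm_sharp}
Let $d\ge3$, $s\ge1$, $d-3<s<d-1$ and $s<t<\lfloor s\rfloor+1$. There are $\omega$ satisfying {\bf (h)} and $\epsilon>0$ with the following property. If $\Omega$ satisfies {\bf (H)} and $\|\Omega-\omega\|_{C^3}<\epsilon$, then
\[
s<\dim_*\rho\le\dim^*\rho\le t
\]
for every $V$ and every local minimizer $\rho$. In particular this holds for $E_\alpha$ with $\alpha$ large, and for some $\Omega$ which is a polynomial.
\end{theorem}

The proof uses the radial projection theorem of Ren \cite[Theorem 1.1]{Ren}, in the following special case. If $A\subset\R^d$ is a Borel set with $\dim_HA\le k$ which lies in no affine $k$-plane, then
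\begin{equation}\label{Ren}
\sup_{\bx\in A}\ \dim_H\Big\{\frac{\by-\bx}{|\by-\bx|}:\ \by\in A\setminus\{\bx\}\Big\}\ge\dim_HA .
\end{equation}

\begin{remark}
For $d-2\le s<d-1$, one can use Lemma \ref{lem_upper} in place of \eqref{Ren} in the proof below. This gives $s<\dim_*\rho\le\dim^*\rho<d-1$. So for Coulomb and more singular kernels, the existence of minimizers of non-integer dimension does not depend on \cite{Ren}.
\end{remark}

We need a set of large dimension with few chord directions. We obtain it as a random linear image of a Cantor set whose difference set is small.

\begin{lemma}\label{lem_random}
Let $2\le k\le d-1$ be an integer and $1\le s<q<k$. There is a closed symmetric set $Z\subset S^{d-1}$ with $D(Z)>s$ and $\dim_HZ\le q$, which does not contain the unit sphere of any $k$-dimensional subspace.
\end{lemma}

\begin{proof}
{\bf STEP 1}: Construction. Fix integers $p$ and $m$ with
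\[
(d-1-q)p>k(d-k),\qquad m>pq .
\]
For a large integer $n$, the integer $b=\lceil n^{2m/(s+q)}\rceil$ satisfies $b\ge2n$ and
\[
\frac sm<\frac{\ln n}{\ln b}<\frac{\ln(2n-1)}{\ln b}<\frac qm .
\]
Define compact subsets of $\R^m$ by
\[
X=\Big\{\sum_{j\ge0}b^{-j}a_j:\ a_j\in\{0,\dots,n-1\}^m\Big\},\qquad
Y=\Big\{\sum_{j\ge0}b^{-j}a_j:\ a_j\in\{1-n,\dots,n-1\}^m,\ a_0\ne0\Big\}.
\]
Then $\dim_HX=m\ln n/\ln b>s$ and $0\notin Y$. The difference of two distinct points of $X$ is a positive multiple of a point of $Y$. Each coordinate projection of $Y$ is covered by $O(\delta^{-q/m})$ intervals of length $\delta$. Hence $Y$ has a $\delta$-net $Y_\delta\subset Y$ with $O(\delta^{-q})$ points. Moreover,
\begin{equation}\label{slice}
\dim_H(Y\cap H)\le pq/m<1\qquad\text{for every subspace $H$ with $\dim H\le p$,}
\end{equation}
because the projection onto a suitable set of $p$ coordinates is injective on $H$.

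Let $L$ be a $d\times m$ matrix with independent standard Gaussian entries. For $s<s'<\dim_HX$ we have $\mathbb E|L\bx|^{-s'}=C|\bx|^{-s'}$. By (A1) and (A2), $\dim_HLX>s$ almost surely. For each $R$, the probability that $|L\by|\le R\delta$ for some $\by\in Y_\delta$ is $O(\delta^{d-q})$. Hence $0\notin LY$ almost surely. The set
\[
Z=\{L\by/|L\by|:\ \by\in Y\}
\]
is then compact and symmetric. It is a Lipschitz image of $Y$, so $\dim_HZ\le q$. Since $LX$ is a $Z$-set, $D(Z)>s$.

{\bf STEP 2}: Exclusion of great spheres. The Grassmannian of $k$-dimensional subspaces of $\R^d$ has a $\delta$-net $\mathcal G_\delta$ with $O(\delta^{-k(d-k)})$ elements. For $R\in\mathbb N$, let $\mathcal N_R(\delta)$ be the number of $(\Pi,\by_1,\dots,\by_p)\in\mathcal G_\delta\times Y_\delta^p$ such that
\[
\det(\by_i\cdot\by_j)_{i,j}\ge1/R,\qquad\dist(L\by_i,\Pi)\le R\delta\quad\text{for all }i .
\]
Under the first condition, the components of $L\by_1,\dots,L\by_p$ orthogonal to $\Pi$ form a Gaussian vector in $\R^{(d-k)p}$ with density at most $C_R$. Therefore
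\[
\delta^{(k-1)p}\,\mathbb E\,\mathcal N_R(\delta)\le C_R\,\delta^{(k-1)p-k(d-k)-qp+(d-k)p}=C_R\,\delta^{(d-1-q)p-k(d-k)} .
\]
The exponent is positive. So, almost surely,
\begin{equation}\label{count}
\delta^{(k-1)p}\mathcal N_R(\delta)\to0\qquad\text{along $\delta=2^{-j}$, for every $R$.}
\end{equation}

Fix $L$ with all these properties, and suppose that $Z$ contains the unit sphere of a $k$-dimensional subspace $\Pi$. This sphere is a Lipschitz image of the compact set $F=Y\cap L^{-1}\Pi$, so $\cH^{k-1}(F)>0$. By (A1), $F$ carries a probability measure $\mu$ with $\mu(\cB(\by;r))\le Cr^{k-1}$. Since $k-1\ge1$, \eqref{slice} shows that $\mu$ vanishes on subspaces of dimension at most $p$. Thus $\mu^{\otimes p}$-almost every $p$-tuple is linearly independent. For large $R$, the tuples with Gram determinant at least $2/R$ have positive measure.

Replace each entry of these tuples by a nearest point of $Y_\delta$. By the growth bound on $\mu$, this produces at least $c\,\delta^{-(k-1)p}$ distinct tuples. If $R$ is large in terms of $\|L\|$ and $\delta$ is small, then each of them, together with an element of $\mathcal G_\delta$ nearest to $\Pi$, is counted by $\mathcal N_R(\delta)$. This contradicts \eqref{count}.
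\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_sharp}]
Let $k=\lfloor s\rfloor+1$ and $q\in(s,t)$, and take $Z$ from Lemma \ref{lem_random}. We claim that $D(Z)\le q$. Suppose that $A$ is a $Z$-set with $\dim_HA>q$.

Assume first that $A$ lies in an affine $k$-plane. Some direction of this plane is outside the closed set $Z$, and the projection along it is bi-Lipschitz on $A$. This gives $\dim_HA\le k-1<q$, which is false. So $A$ lies in no affine $k$-plane. By (A4), $A$ has a compact subset with dimension in $(q,k]$. Adding finitely many points of $A$, we may assume that this subset lies in no affine $k$-plane either. Then \eqref{Ren} gives $\dim_HZ>q$, a contradiction.

Thus $s<D(Z)<t$. Choose a smooth even $\omega\ge0$ whose zero set is exactly $Z$, and apply Theorems \ref{thm_lower} and \ref{thm_large}. The last assertion holds because even polynomials are dense among even functions in $C^3(S^{d-1})$.
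\end{proof}

\section{The planar case}\label{sec_plane}

The conclusions of Theorems \ref{thm_cubic} and \ref{thm_sharp} hold for every quadratic attraction. No planar Riesz kernel behaves in this way. In the LIC case, which includes all $1\le s<2$, the minimizer has a density on an ellipse or on a segment \cite{CS2,FMMRSV}. The next theorem covers all remaining kernels.

\begin{theorem}\label{thm_wall}
Let $d=2$ and $0<s<1$. Let $\Omega$ satisfy {\bf (H)}, and suppose that $\tilde\Omega$ takes a negative value. Then, for some positive definite quadratic form $V$, the energy $E$ has a global minimizer which is absolutely continuous with respect to length on a segment.
\end{theorem}

As in \cite{CMMRSV,CS2}, we compare $\Wr$ with a smaller LIC kernel. The new point is that a suitable kernel always exists, and is given by a resolvent.

\begin{proof}
We regard even functions on $S^1$ as $\pi$-periodic functions of the angle. By \cite[Corollary 2.3]{CS2}, $\Omega=Tf$, where
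\[
f(\theta)=\tilde\Omega\Big(\theta+\frac\pi2\Big),\qquad (Tf)(\theta)=\tau_s\int_{-\pi}^\pi|\sin(\theta-\varphi)|^{-s}f(\varphi)\rd\varphi,
\]
and $\tau_s>0$. The eigenvalues $t_n$ of $T$ on the functions $e^{2in\theta}$ are positive. Indeed, $|2\sin\theta|^{-s}=|(1-e^{2i\theta})^{-s/2}|^2$, and $(1-z)^{-s/2}$ has positive, square summable Taylor coefficients.

For $\lambda\ge0$, put $v_\lambda=(1+\lambda T)^{-1}\Omega$. This function is smooth, and depends continuously on $\lambda$ in the uniform norm. We have $v_0=\Omega>0$. The Fourier coefficients of $\lambda v_\lambda$ are those of $f$ multiplied by $\lambda t_n/(1+\lambda t_n)$, so $\lambda v_\lambda\to f$ uniformly as $\lambda\to\infty$. Since $f$ takes a negative value, $\min v_\lambda=0$ for some $\lambda>0$. After a rotation, $v_\lambda(\pi/2)=0$.

The function $\Omega_*=\Omega-v_\lambda=T(\lambda v_\lambda)$ satisfies {\bf (H)}, and $\tilde\Omega_*(\cdot+\pi/2)=\lambda v_\lambda$. Hence
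\[
\Omega_*\le\Omega,\qquad\Omega_*\Big(\frac\pi2\Big)=\Omega\Big(\frac\pi2\Big),\qquad\tilde\Omega_*\ge0,\qquad\tilde\Omega_*(0)=0 .
\]
In particular $\tilde\Omega_*(\varphi)=O(\sin^2\varphi)$, and
\[
V(\bx)=\int_{-\pi}^\pi\frac{(x_1\cos\varphi+x_2\sin\varphi)^2}{|\sin\varphi|^{2+s}}\,\tilde\Omega_*(\varphi)\rd\varphi
\]
is a finite, positive definite quadratic form. Let $W_*=|\bx|^{-s}\Omega_*+V$, with energy $E_*$. By \cite[Lemma 3.5]{CS2}, there is a probability measure $\rho_0=C\delta(x_1)(R^2-x_2^2)_+^{(1+s)/2}$ such that $W_**\rho_0$ equals its global minimum everywhere on $\supp\rho_0$. Since $W_*$ is LIC, $\rho_0$ minimizes $E_*$. Therefore
\[
E[\rho]\ge E_*[\rho]\ge E_*[\rho_0]=E[\rho_0]
\]
for every probability measure $\rho$.
\end{proof}

\appendix

\section{Notation and facts on Hausdorff dimension}\label{app}

The open ball with center $\bx$ and radius $r$ is $\cB(\bx;r)$, and $\cH^t$ is the $t$-dimensional Hausdorff measure. The family of half-open dyadic cubes of side $2^{-n}$ is $\cQ_n$, and $Q_n(\bx)$ is the one which contains $\bx$. The $t$-energy of a measure is $I_t(\mu)=\iint|\bx-\by|^{-t}\rd\mu\rd\mu$. The following facts can be found in \cite{BP,Ma}.
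\begin{itemize}
\item[(A1)] Frostman's lemma. A compact set with $\cH^t(A)>0$ carries a probability measure with $\mu(\cB(\bx;r))\le Cr^t$ for all balls. Such a measure has $I_{t'}(\mu)<\infty$ for $t'<t$.
\item[(A2)] If $\mu(\cB(\bx;r))\le Cr^t$ for all $\bx\in\supp\mu$ and all small $r$, or if $I_t(\mu)<\infty$, then $\mu$ vanishes on sets of Hausdorff dimension less than $t$.
\item[(A3)] Billingsley's lemma. For a finite measure $\mu$, the set where $\liminf_n\big(-n^{-1}\log_2\mu(Q_n(\bx))\big)\le t$ has Hausdorff dimension at most $t$.
\item[(A4)] A compact set of dimension greater than $t$ has a compact subset of dimension exactly $t$.
\end{itemize}

\end{document}
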